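\documentclass[a4paper]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\CSH}{\textsc{ConHalving}}
\newcommand{\PC}{\textsc{Pure-Circuit}}
\newcommand{\xx}{\mathbf{x}}

\title{Consensus-Halving with Many Cuts or Large Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In the \emph{Consensus-halving} problem, an interval is cut into pieces, which are grouped into two portions whose values differ by at most $\epsilon$ for each of $n$ agents. A solution with $n$ cuts always exists. Finding one is known to be hard for $\epsilon<1/3$, but the known reductions tolerate only $n^{1-\Omega(1)}$ additional cuts. Using the recent PCP theorem for PPAD, we prove that there is an absolute constant $\delta>0$ such that the problem is PPAD-hard with $(1+\delta)n$ cuts, for every $\epsilon<1/3$. For fixed positive $\epsilon$, this number of additional cuts is optimal up to a constant factor. We also prove that hardness does not extend to all $\epsilon<1$: a polynomial-time algorithm uses at most $n$ cuts and leaves a constant fraction of every agent's value in each portion. The best previous guarantee was a fraction $1/(2n)$.
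\end{abstract}

\section{Introduction}

Suppose that a stretch of coast is to be shared between two towns, and that $n$ surveyors, each with her own opinion of what the coast is worth, must all approve the division. It is always possible to satisfy them with $n$ boundary posts, but it can be very hard to work out where the posts should go. Does it help to allow one per cent more posts? Does it help if each surveyor only asks that neither town gets a negligible part?

These are questions about the \emph{Consensus-halving problem} \cite{SS03}, whose approximate version has two parameters: the number of cuts, and the discrepancy $\epsilon$ that an agent tolerates between the two portions. Filos-Ratsikas, Frederiksen, Goldberg and Zhang \cite{FFGZ} proved that the problem is PPAD-hard for a small constant $\epsilon$, even with $n+k$ cuts for a constant $k$. Later work raised the discrepancy to any $\epsilon<1/3$ \cite{LXY}, raised the number of cuts to $n+n^{1-c}$ for any constant $c>0$ \cite{FHSZ,DFHM22}, and strengthened PPAD to PPA.

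Both questions above were left open. Additional cuts have been handled by taking many disjoint copies of a hard instance, so that one copy receives none of them. This cannot work once there is a linear number of additional cuts. As for large discrepancies, no efficient algorithm with $n$ cuts was known for any constant $\epsilon<1$, to the best of our knowledge.

\subsection{Our results}

We answer the first question negatively and the second one positively.

\begin{itemize}
\item We prove that there is an absolute constant $\delta>0$ such that, for every $\epsilon<1/3$, finding an $\epsilon$-approximate solution with $(1+\delta)n$ cuts is PPAD-hard (Theorem~\ref{thm:hard}). This holds even if any $\delta n$ of the agents may be ignored. For fixed $\epsilon>0$, a solution with $O(n)$ cuts can be found in polynomial time \cite{AG}. Hence, unless $\mathrm{PPAD}\subseteq\mathrm{FP}$, the number of additional cuts that efficient algorithms need is $\Theta(n)$ for every fixed $\epsilon\in(0,1/3)$.

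\item We deduce that splitting a necklace with six beads of each of $n$ colours is PPAD-hard with $(1+\delta)n$ cuts (Corollary~\ref{cor:necklace}). With $3n$ cuts this task is easy.

\item We prove that there is an absolute constant $\epsilon_0<1$ such that an $\epsilon_0$-approximate solution with at most $n$ cuts can be found in deterministic polynomial time (Theorem~\ref{thm:easy}). So the constant in the hardness theorem of \cite{FFGZ} cannot be pushed all the way to $1$, unless $\mathrm{PPAD}\subseteq\mathrm{FP}$. Our $\epsilon_0$ is extremely close to $1$, and we do not determine the exact threshold.
\end{itemize}

\noindent The hardness results use the PCP theorem for PPAD, which was conjectured in \cite{BPR} and whose proof appears in a recent preprint \cite{OpenAI}. It enters only through Lemma~\ref{lem:pcp}. The algorithm does not depend on it.

\subsection{Related work}

The existence of an exact solution with $n$ cuts follows from the theorem of Hobby and Rice \cite{HR}. Simmons and Su \cite{SS03} gave a proof through Tucker's Lemma, and the discrete analogue is the necklace splitting theorem \cite{GW,AW}. After the PPAD-hardness result of \cite{FFGZ}, Filos-Ratsikas and Goldberg proved PPA-completeness, first for inverse-exponential $\epsilon$ \cite{FG18} and then for inverse-polynomial $\epsilon$ \cite{FG19}. Filos-Ratsikas, Hollender, Sotiraki and Zampetakis \cite{FHSZ} extended this to $n+n^{1-c}$ cuts. Deligkas, Fearnley, Hollender and Melissourgos \cite{DFHM22} obtained the same conclusion for every $\epsilon<1/5$.

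Very recently, Liu, Xing and Yan \cite{LXY} proved that with $n$ cuts, achieving discrepancy strictly below $1/3$ is PPA-complete, whereas achieving discrepancy $1/3$ is in PPAD. Their work is the closest to our reduction. Our majority gadget is their implication gate. The use of auxiliary agents to reverse signs also comes from that gate, and our purifying gadget is modelled on their collector. They determine the output of the gate when both inputs are Boolean, and we show that one Boolean input is enough whenever it decides the result. The observation that a stray cut changes the meaning of the two labels is central to the PPA-hardness proofs above. Our reduction must survive such changes all along the interval, so every gate carries its own reference label. We reduce from the \PC\ problem of \cite{DFHM24}, in the robust form studied in \cite{DFHM26}.

On the algorithmic side, Alon and Graur \cite{AG} find an $\epsilon$-approximate solution with $n(2+\lceil\log_2(1/\epsilon)\rceil)$ cuts. With $n$ cuts they guarantee that each portion is worth at least $1/(2n)$ to every agent, which corresponds to $\epsilon=1-1/n$. Discrepancy $1/2$ is achievable with $n$ cuts when every valuation is uniform on a single interval \cite{FHSZ}. The last phase of our algorithm follows \cite{AG} in applying linear algebra to pieces of small total value, and it uses the rounding theorem of Beck and Fiala \cite{BF}.

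\section{Preliminaries}

The object is an interval, which we may rescale to $[0,1]$. Each agent $i\in\{1,\dots,n\}$ has a probability measure $\mu_i$ on it, whose density is a step function given explicitly by rational numbers. A \emph{division} is a step function $f$ with values in $\{+1,-1\}$. Its \emph{cuts} are the points where it changes sign, and we ignore its values at single points. The \emph{discrepancy} of agent $i$ is $|d_i(f)|$, where $d_i(f)=\int f\,d\mu_i$.

\begin{problem}{$(n,k,\epsilon)$-\CSH}

\textbf{Input:} The densities of $\mu_1,\dots,\mu_n$.

\textbf{Output:} A division $f$ with at most $k$ cuts such that $|d_i(f)|\le\epsilon$ for all $i$.
\end{problem}

\noindent For $k\ge n$ this is a total search problem. We refer to \cite{Pap} for the classes PPAD and PPA, whose definitions we will not need, and we write FP for the search problems solvable in polynomial time.

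\subsection{Pure Circuits}

A \emph{pure circuit} consists of a set $V$ of nodes and a set of gates. Each gate involves three distinct nodes, every node is the output of exactly one gate, and cycles are allowed. There are two types of gates, and an assignment $\xx:V\to\{0,1,\bot\}$ satisfies them under the following conditions.
\begin{itemize}
\item A NAND gate has inputs $u,v$ and output $w$. If $\xx[u]=\xx[v]=1$, then $\xx[w]=0$. If $\xx[u]=0$ or $\xx[v]=0$, then $\xx[w]=1$.
\item A PURIFY gate has input $u$ and outputs $v,w$. At least one of $\xx[v],\xx[w]$ is in $\{0,1\}$. If $\xx[u]\in\{0,1\}$, then $\xx[v]=\xx[w]=\xx[u]$.
\end{itemize}

\begin{problem}{$\delta_0$-\PC}

\textbf{Input:} A pure circuit with $M$ gates.

\textbf{Output:} An assignment that satisfies at least $(1-\delta_0)M$ gates.
\end{problem}

\noindent The PCP theorem for PPAD \cite{OpenAI} states that, for some positive constants $\epsilon'$ and $\delta'$, it is PPAD-hard to satisfy all but a $\delta'$ fraction of the gates of a generalized circuit within error $\epsilon'$. By \cite[Theorem 2.2]{DFHM26}, it is equivalent to the following statement.

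\begin{lemma}[\cite{OpenAI,DFHM26}]\label{lem:pcp}
There is a constant $\delta_0>0$ such that $\delta_0$-\PC\ is PPAD-hard, even when every node is the input to exactly one gate.
\end{lemma}

\section{$(n,(1+\delta)n,\epsilon)$-\CSH\ is PPAD-hard}\label{sec:hard}

We will simulate each gate of a pure circuit by a constant number of agents, who force as many cuts into a private interval as they contribute to the budget. An additional cut then damages only one gate directly. However, it also exchanges the two signs everywhere to its right. We therefore encode a bit by whether two intervals have equal or opposite signs, and we let each gate translate its inputs into its own convention.

Fix a division $f$. For an interval $J$, let $[J]\in[-1,1]$ be the average of $f$ over $J$. We call $J$ \emph{pure} if $[J]=\pm1$. We say that $J$ \emph{contains} a sign if $f$ takes that sign on a subinterval of $J$ of positive length. A cut is \emph{inside} $J$ if it is in the interior of $J$.

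\subsection{Signed instances}

It is convenient to allow negative values at first. In a \emph{signed instance}, the object is tiled by \emph{blocks} of length $1$ or $2$. Every block $B$ has one owner and a sign $s(B)\in\{\pm1\}$. Every agent owns at most five blocks, of total length $6$. An agent is \emph{satisfied} if
\[
\Big|\sum_{B\text{ owned by her}} s(B)\,\frac{|B|}{2}\,[B]\Big|<1 .
\]
If all signs are $+1$, this is an ordinary instance in which each measure is uniform on its owner's blocks. Being satisfied then means having discrepancy less than $1/3$.

\begin{lemma}\label{lem:signs}
From a signed instance with $n'$ agents, we can construct an instance with all signs $+1$ and $n\le 6n'$ agents that has the following property. Any division of the new instance with at most $n+k$ cuts and $z$ unsatisfied agents yields a division of the signed instance with $z'\le z$ unsatisfied agents and at most $n'+k+2(z-z')$ cuts.
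\end{lemma}

\begin{proof}
Between any two consecutive blocks of opposite signs, insert a \emph{wall}, which is an interval of length $6$ owned by a new agent. Then make all signs $+1$. The number of walls is $n-n'\le 5n'$.

Given a division $f$, delete the walls and let $f'=s(B)f$ on each original block $B$. An original agent is satisfied by $f'$ exactly when she is satisfied by $f$, so $z-z'$ walls have unsatisfied owners. Away from the walls, $f$ and $f'$ have the same cuts.

Consider a wall whose owner is satisfied. It contains both signs. If $f$ has the same sign just before and just after the wall, then $f$ has at least two cuts in the closed wall and $f'$ has one in its place. Otherwise $f$ has at least one and $f'$ has none. So deleting this wall saves a cut. Deleting any other wall adds at most one cut. Thus $f'$ has at most $n+k-(n-n')+2(z-z')$ cuts.
\end{proof}

\subsection{The gadgets}

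A \emph{wire} is an interval made of consecutive blocks of length $2$, one for each agent that reads it. A \emph{literal} is an expression $\pm W$, where $W$ is a wire. Its value is $[\pm W]=\pm[W]$, and it is pure if $W$ is. An agent \emph{reads} $\pm W$ by owning a block $B$ of $W$ with sign $\pm1$. She then receives the input $\pm[B]\in[-1,1]$, which equals the value of the literal whenever the literal is pure.

\medskip

\noindent\textbf{\emph{Majority gadget.}} This gadget consists of the consecutive intervals
\[
\begin{array}{|c|c|c|c|c|c|c|c|c|c|}\hline
L & A_1 & D & B_1 & A_2 & E_1 & O & E_2 & B_2 & R\\ \hline
\end{array}
\]
where $O$ is the output wire, $L,E_1,E_2,R$ are blocks of length $1$, and the others are blocks of length $2$. It has three agents, two of whom read literals and receive inputs $x$ and $y$. The blocks and signs are assigned so that the three agents are satisfied when, respectively,
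\[
\big|x+[A_1]-[A_2]\big|<1,\qquad \big|y+[B_1]-[B_2]\big|<1,\qquad |\Delta|<1,
\]
where $\Delta=[D]+\frac12\big([L]+[E_1]+[E_2]+[R]\big)$.

\begin{lemma}\label{lem:maj}
Suppose that the agents of a majority gadget are satisfied. Then there are at least three cuts inside it. If there are exactly three, and $P$ is the sign at its left end, then $[O]=P$ whenever $x=P$ or $y=P$, and $[O]=-P$ whenever $x=y=-P$.
\end{lemma}

\begin{proof}
The first inequality has two consequences, and the second has the same ones for $y,B_1,B_2$.
\begin{itemize}
\item[(a)] $A_1$ and $A_2$ contain a common sign, because $|[A_1]-[A_2]|<2$.
\item[(b)] If $x=\pm1$, then $0<x([A_2]-[A_1])<2$. So $A_1$ contains $-x$, $A_2$ contains $x$, and at least one of them is not pure.
\end{itemize}
We count cuts as in \cite[Lemma 3.1]{LXY}. Let $a$ be a common sign of $A_1,A_2$ and let $b$ be one of $B_1,B_2$. If $a\ne b$, then $A_1,B_1,A_2,B_2$ exhibit three sign changes. Suppose that $a=b$. Each of $D$ and $E_1\cup E_2$ lies between two of these four blocks, and accounts for two cuts if it contains $-a$. At least one of them does, as $|\Delta|<1$. If only one does, then $|\Delta|<1$ forces $L$ or $R$ to contain $-a$, which gives a third cut.

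Now let there be exactly three cuts. By negating $f$ we may assume that $P=+1$. The cuts divide the gadget into pieces $I_1,I_2,I_3,I_4$ with signs $+,-,+,-$. Below, ``meets'' refers to an intersection of positive length.

\emph{Case $x=1$.} By (b), $A_1$ meets $I_2$ and $A_2$ meets $I_3$. Suppose that $O$ contains $-1$. Then $O$ meets $I_4$, so $E_2,B_2,R\subseteq I_4$. By (a), $B_1$ contains $-1$, and so it meets $I_2$. Hence $D\subseteq I_2$. Now $[D]=[E_2]=[R]=-1$ gives $\Delta\le-1$, a contradiction.

\emph{Case $y=1$.} By (b), $B_1$ meets $I_2$ and $B_2$ meets $I_3$. Suppose that $O$ contains $-1$. Then $O$ meets $I_2$, so $A_2,E_1\subseteq I_2$. By (a), $A_1$ meets $I_2$, so $D,B_1\subseteq I_2$. By (b), $B_2$ is not pure, so it meets $I_2$ or $I_4$. Accordingly $[E_2]=-1$ or $[R]=-1$. Together with $[D]=[E_1]=-1$, this again gives $\Delta\le-1$.

\emph{Case $x=y=-1$.} Suppose that $O$ contains $+1$. By (b), the intervals $B_1,A_2,O,B_2$ contain $+,-,+,-$, so they meet $I_1,I_2,I_3,I_4$ respectively. In particular $L,A_1,D\subseteq I_1$. Since $\Delta<1$, both $E_1$ and $E_2$ contain $-1$. So $E_1$ meets $I_2$ and $E_2$ meets $I_4$, and hence $B_2\subseteq I_4$. As $A_1$ and $B_2$ are pure, (b) requires a cut inside $B_1$ and another inside $A_2$. But at most one cut precedes $E_1$, a contradiction.
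\end{proof}

\noindent\textbf{\emph{Purifying gadget.}} This gadget consists of consecutive intervals $C_1,O_1,O_2,C_2$, where $C_1,C_2$ are blocks of length $2$ and $O_1,O_2$ are output wires. It has one agent. She reads a literal, receives an input $x$, and is satisfied when $|x-[C_1]-[C_2]|<1$.

\begin{lemma}\label{lem:pur}
Suppose that the agent of a purifying gadget is satisfied. Then there is a cut inside it. If there is exactly one, then at least one of $O_1,O_2$ is pure, and $[O_1]=[O_2]=x$ whenever $x=\pm1$.
\end{lemma}

\begin{proof}
Without a cut we would have $[C_1]+[C_2]=\pm2$, and the agent would not be satisfied. A single cut is inside at most one of the two wires. If $x=\pm1$, then $x([C_1]+[C_2])>0$, so both $C_1$ and $C_2$ contain $x$. With one cut, everything between them has sign $x$.
\end{proof}

\subsection{The reduction}

Take a pure circuit with $M$ gates in which every node is the input to exactly one gate. For each gate $g$ we build an interval called its \emph{module}, and we place the modules side by side in any order. The module of $g$ consists of a \emph{reference wire} $S_g$ followed by gadgets. For each output node $v$ of $g$, we write $S_v=S_g$, and the module provides a literal $X_v$. A division will be decoded by
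\begin{equation}\label{eq:decode}
\xx[v]=\begin{cases}1,&\text{if }[X_v]\,[S_v]=1,\\ 0,&\text{if }[X_v]\,[S_v]=-1,\\ \bot,&\text{otherwise.}\end{cases}
\end{equation}

For literals $\ell$ and $\ell'$, we create a literal $\ell\vee\ell'$ in a module as follows. Append a majority gadget to the module. If it is the $j$-th gadget there, put $\sigma=(-1)^{j-1}$. Let the gadget read $\sigma\ell$ and $\sigma\ell'$, and let $\ell\vee\ell'$ be $\sigma O$, where $O$ is its output wire.

For each input node $u$ of $g$, the module of $g$ first uses three gadgets to create
\[
Y_u=\big(-(X_u\vee S_u)\big)\vee\big(-((-X_u)\vee(-S_u))\big).
\]
If $g$ is a NAND gate with inputs $u,v$ and output $w$, the module then creates $X_w=(-Y_u)\vee(-Y_v)$. If $g$ is a PURIFY gate with input $u$ and outputs $v,w$, the module ends with a purifying gadget that reads $Y_u$, and $X_v,X_w$ are its two output wires. Every wire is read by some agent, and the result is a signed instance with $n'\le21M$ agents.

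Let $n_g$ be the number of agents in the gadgets of module $g$. Given a division, call the module \emph{good} if these agents are all satisfied and there are exactly $n_g$ cuts inside it.

\begin{lemma}\label{lem:good}
If the module of $g$ is good, then the assignment \eqref{eq:decode} satisfies $g$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:maj} and~\ref{lem:pur}, each gadget has exactly as many cuts inside it as it has agents, and there is no other cut inside the module. So $S_g$ is pure, say with sign $P$. Every gadget has an odd number of cuts, so the $j$-th one begins with sign $(-1)^{j-1}P$.

Call a literal \emph{true} if its value is $P$, and \emph{false} if its value is $-P$. Negation exchanges true and false. By Lemma~\ref{lem:maj} and the choice of $\sigma$, a literal $\ell\vee\ell'$ created in this module is true if at least one of $\ell,\ell'$ is true, and it is false if both are false.

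Let $u$ be an input of $g$. If $\xx[u]=1$, then $X_u$ and $S_u$ are both true or both false, so $Y_u$ is true. If $\xx[u]=0$, then one is true and the other is false, so $Y_u$ is false. This step assumes nothing about the module that provides $X_u$ and $S_u$.

For an output $v$ of $g$, we have $\xx[v]=1$ exactly when $X_v$ is true, and $\xx[v]=0$ exactly when $X_v$ is false. The NAND conditions now follow from the property of $\vee$, and the PURIFY conditions follow from Lemma~\ref{lem:pur}.
\end{proof}

\begin{theorem}\label{thm:hard}
There is a constant $\delta>0$ such that $(n,(1+\delta)n,\epsilon)$-\CSH\ is PPAD-hard for every $\epsilon\in[0,1/3)$. More strongly, it is PPAD-hard to find a division with at most $(1+\delta)n$ cuts in which at least $(1-\delta)n$ agents have discrepancy less than $1/3$. This holds even if every measure is uniform on a union of at most five intervals.
\end{theorem}

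\begin{proof}
Let $\delta=\delta_0/630$, with $\delta_0$ from Lemma~\ref{lem:pcp}. Apply Lemma~\ref{lem:signs} to the signed instance above. This gives an instance with $n\le126M$ agents. Take a division of it with at most $(1+\delta)n$ cuts and $z\le\delta n$ unsatisfied agents. It yields a division of the signed instance with $z'\le z$ unsatisfied agents and at most $n'+\delta n+2(z-z')$ cuts.

Suppose that module $g$ has $n_g+e_g$ cuts inside it and $z_g$ unsatisfied agents. At most $z_g$ of its gadgets have fewer cuts than agents, so $e_g\ge-3z_g$. Thus the integer $e_g+4z_g$ is non-negative, and it is zero only if the module is good. The number of modules that are not good is therefore at most
\[
\sum_g(e_g+4z_g)\le\delta n+2(z-z')+4z'\le5\delta n\le\delta_0M .
\]
By Lemma~\ref{lem:good}, the assignment \eqref{eq:decode} solves $\delta_0$-\PC. The construction and the decoding both take polynomial time.
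\end{proof}

\begin{corollary}\label{cor:necklace}
Given an open necklace with six beads of each of $n$ colours, it is PPAD-hard to split it with at most $(1+\delta)n$ cuts so that each of two thieves receives three beads of every colour.
\end{corollary}

\begin{proof}
In the instance of Theorem~\ref{thm:hard}, turn each unit of length into a bead coloured by its owner. A fair split is a division with discrepancy zero.
\end{proof}

\noindent For comparison, $3n$ cuts suffice in polynomial time. Replace each colour by three colours with two beads each, and use the greedy algorithm of \cite{AG} for such necklaces.

\section{$(n,n,\epsilon_0)$-\CSH\ is in FP for some $\epsilon_0<1$}\label{sec:easy}

We now show that the problem becomes easy when the discrepancy is a large enough constant, without any additional cuts.

\begin{theorem}\label{thm:easy}
There is a constant $\epsilon_0<1$ such that $(n,n,\epsilon_0)$-\CSH\ can be solved in deterministic polynomial time.
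\end{theorem}

The \emph{share} of agent $i$ in a set $Y$ under a division $f$ is
\[
\min_{s=\pm1}\mu_i\big(Y\cap\{f=s\}\big)=\frac12\Big(\mu_i(Y)-\Big|\int_Y f\,d\mu_i\Big|\Big).
\]
When $Y$ is not mentioned, it is $[0,1]$. We will give every agent a share of at least a constant $\tau>0$, which proves the theorem with $\epsilon_0=1-2\tau$.

We first describe the idea. If each agent makes one random cut, most agents get a constant share, and the few that fail can be repaired with further cuts. The difficulty is that there may be no cuts to spare, since some instances need all $n$. So we begin by spending one cut on each agent who has an interval almost to herself. When no such agent is left, the remaining agents overlap so much that a constant fraction of them can do without a cut of their own. The saved cuts pay for the repair.

\subsection{Constants and tools}

We use the following constants, which we have not tried to optimize:
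\[
q=10^7,\quad \beta=\frac1{200q},\quad H=\frac{400}{\beta},\quad \alpha=\frac1{64H^3(q+1)},\quad r=\frac{2q}{\alpha},\quad \rho=\frac1{4r},\quad t=500,\quad \tau=4^{-t-2}.
\]
Here $r$ is an even integer and $q/\rho<3\cdot10^{59}<(4/3)^t$. We have
\begin{equation}\label{eq:const}
(3/4)^t\le\rho/q,\qquad 4^{-t}\le\rho/2,\qquad \tau\le\alpha\le\beta,\qquad 64t+48\le q/200 .
\end{equation}

The algorithm keeps a partition of $[0,1]$ into intervals called \emph{atoms}. A \emph{run} is a union of consecutive atoms. A \emph{multiplier} is a division that is constant on every atom. Multiplying a division by a multiplier does not change any agent's share in any atom. The number of cuts of a product is at most the total number of cuts of its factors.

To \emph{chop} a run $J$ by a measure $\nu$ at level $w$, we scan its atoms from the left and close the current run as soon as its measure reaches $w$. The closed runs are called \emph{full}, and there may be one leftover run of measure less than $w$. Chopping creates at most $\nu(J)/w$ boundaries. If every atom has measure at most $\kappa$, then every resulting run has measure less than $w+\kappa$.

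\begin{lemma}\label{lem:halve}
Let $Y$ be a union of atoms, let $h$ be a division, and let $\nu_1,\dots,\nu_k$ be measures with rational step densities and $\nu_l(Y)>0$. Suppose that $\sum_l\nu_l(A)/\nu_l(Y)\le1/8$ for every atom $A\subseteq Y$. Then we can find, in polynomial time, a multiplier $\chi$ with at most $8k$ cuts such that $|\int_Y h\chi\,d\nu_l|\le\nu_l(Y)/2$ for all $l$.
\end{lemma}

\begin{proof}
Chop $[0,1]$ by the measure $\sum_l\nu_l(\,\cdot\cap Y)/\nu_l(Y)$ at level $1/8$. This creates at most $8k$ boundaries. For each resulting run $J$, the vector with coordinates $\int_{J\cap Y}h\,d\nu_l/\nu_l(Y)$ has $\ell_1$-norm at most $1/4$. The Beck--Fiala theorem \cite{BF} says that vectors of $\ell_1$-norm at most $c$ can be given signs, in polynomial time, so that their signed sum has $\ell_\infty$-norm at most $2c$. Let $\chi$ take these signs on the runs.

For completeness we recall the argument of \cite{BF}. Start with all coefficients zero. Call a coordinate active if its absolute values, summed over the vectors whose coefficients are still in $(-1,1)$, exceed $c$. There are fewer active coordinates than such vectors. So we can move these coefficients, keeping the active coordinates of the sum at zero, until another one reaches $\pm1$. Repeat this until all are $\pm1$. A coordinate changes by at most $2c$ after it becomes inactive.
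\end{proof}

\subsection{From the instance to a kernel}

\begin{lemma}\label{lem:kernel}
In polynomial time we can find a set $U$ of agents, a partition into $O(n)$ atoms and a division $f$ such that, with $m=|U|$ and $\lambda=\sum_{i\in U}\mu_i$, the following hold.
\begin{enumerate}
\item[(K1)] The division $f$ has at most $n-m$ cuts.
\item[(K2)] Every agent outside $U$ has share at least $\tau$ in some atom.
\item[(K3)] Every atom $A$ has $\lambda(A)\le\tau$.
\item[(K4)] If $i\in U$ and $J$ is a run with $\mu_i(J)\ge5\tau$, then $\lambda(J)-\mu_i(J)>\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with all agents in $U$, with $f\equiv1$, and with $n/\tau$ atoms of $\lambda$-measure $\tau$. Then (K1)--(K3) hold.

Suppose that (K4) fails for $i$ and $J$. By (K3), the shortest initial run of $J$ with $\mu_i$-measure at least $2\tau$ has $\mu_i$-measure less than $3\tau$. So its right endpoint $p$ splits $J$ into two runs of $\mu_i$-measure at least $2\tau$. In each of them, choose a sign that occupies $\mu_i$-measure at least $\tau$. If the two chosen signs are equal, negate $f$ to the right of $p$. Agent $i$ now has share at least $\tau$ in $J$. We have added at most one cut, and no share in an existing atom has changed.

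Remove $i$ from $U$ and merge $J$ into one atom. This preserves (K1) and (K2). It also preserves (K3), because the remaining agents have total measure at most $\tau$ on $J$. After at most $n$ such steps, (K4) holds.
\end{proof}

\noindent From now on $U$, $f$ and the atoms are fixed. If $m=0$ we are done, so assume $m\ge1$. It remains to find a multiplier with at most $m$ cuts whose product with $f$ gives share at least $\tau$ to every agent in $U$. In what follows, ``agent'' means a member of $U$.

\subsection{Saving cuts in the kernel}

Chop $[0,1]$ by $\lambda$ at level $200$, and call the resulting runs \emph{windows}. They have at most $m/200$ boundaries, so there are at most $2m$ of them. Agent $i$ is \emph{heavy} in a window $W$ if $\mu_i(W)\ge\beta$, and \emph{light} otherwise. Since $\lambda(W)<201$, at most $H$ agents are heavy in any window. An agent is \emph{scattered} if the windows in which she is light have total measure at least $1/100$ for her.

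A \emph{menu} for an agent is a set of $q$ points that split $[0,1]$ into $q+1$ runs, each of measure at least $\alpha$ for her. Every agent has a menu, obtained by chopping by her own measure at level $\alpha$ and keeping the first $q$ boundaries. Two agents are \emph{compatible} if they have a common menu. This can be tested greedily, by closing a run as soon as both agents give it measure at least $\alpha$.

Choose a maximal family of disjoint compatible pairs among the agents that are not scattered. An agent who is neither scattered nor paired is \emph{single}. Let $s$ be the number of scattered agents, and let $p$ be the number of pairs.

\begin{lemma}\label{lem:save}
$s+p\ge m/100$.
\end{lemma}

\begin{proof}
Suppose not. We will find two compatible single agents, contradicting maximality.

Call an agent \emph{resident} in a window if she is single and heavy in it. On each window, let the \emph{noise} be the sum of the measures of the agents that are not resident there. The scattered and paired agents contribute $s+2p<2m/100$ to the total noise. Each single agent contributes less than $1/100$. So the total noise is less than $3m/100$.

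Chop each window by $\lambda$ at level $6\tau$, and call the full runs \emph{cells}. The leftover runs have total measure at most $12\tau m\le m/8$, and each cell has measure less than $7\tau$. Hence there are at least $m/(8\tau)$ cells. Fewer than $6m/(100\tau)$ of them have noise greater than $\tau/2$. So at least $m/(16\tau)$ cells have noise at most $\tau/2$, and we call these cells \emph{quiet}.

Let $J$ be a quiet cell, and let $i$ be the resident of its window with the largest measure on $J$. We have $\lambda(J)-\mu_i(J)>\tau$. This follows from (K4) if $\mu_i(J)\ge5\tau$, and from $\lambda(J)\ge6\tau$ otherwise. So the other residents together have measure more than $\tau/2$ on $J$, and one of them, say $j$, satisfies
\[
\mu_i(J)\ge\mu_j(J)\ge\frac{\tau}{2H}.
\]
Assign $J$ to the pair $\{i,j\}$.

Each window has at most $H^2/2$ pairs of residents, so at most $mH^2$ pairs receive cells. Some pair therefore receives at least $1/(16\tau H^2)$ cells, and this number is at least $q+1$ because $\tau\le\alpha$. Divide these cells, in order, into $q+1$ groups of at least $1/(32\tau H^2(q+1))$ cells each. For both agents of the pair, every group has measure at least
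\[
\frac{1}{32\tau H^2(q+1)}\cdot\frac{\tau}{2H}=\alpha .
\]
The right endpoints of the first $q$ groups form a common menu.
\end{proof}

\begin{lemma}\label{lem:most}
In polynomial time we can find a multiplier $g$ with at most $m-m/200$ cuts such that all but at most $4m/q$ agents have share at least $\rho$ under $fg$.
\end{lemma}

\begin{proof}
First let $g$ be the product of the following independent random factors.
\begin{itemize}
\item For each window, a factor that is a uniformly random sign on that window and $+1$ elsewhere.
\item For each single agent, a factor that is $+1$ to the left and $-1$ to the right of a uniformly random point of her menu.
\item For each pair, one factor of the same kind, using a common menu.
\end{itemize}
By Lemma~\ref{lem:save}, every outcome has at most $m/200+(m-s-p)\le m-m/200$ cuts. We claim that each agent $i$ has share less than $\alpha/2$ under $fg$ with probability at most $1/q$.

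Suppose that $i$ is single or paired, and fix all factors except hers. Let $h$ and $h'$ be the divisions $fg$ that result from two different points of her menu. They agree on the first run of the menu and are opposite on a run between the two points. So $hh'$ takes each sign on a set of $\mu_i$-measure at least $\alpha$. If both $h$ and $h'$ gave her share less than $\alpha/2$, then $hh'$ would be constant outside a set of $\mu_i$-measure less than $\alpha$. Hence at most one of the $q$ points fails.

Suppose that $i$ is scattered. The windows in which she is light have total measure at least $2q\beta$. So we can greedily form $q$ disjoint groups of them, each with $\mu_i$-measure in $[\beta,2\beta)$. In each group, some sign of $fg$ occupies measure at least $\beta/2\ge\alpha/2$. Now multiply $g$ on each group by a further independent random sign, which does not change its distribution. The agent can fail only if the $q$ chosen signs all become equal. This has probability $2^{1-q}\le1/q$, and the claim follows.

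By the claim, $|d_i(fg)|\le1-\alpha$ with probability at least $1-1/q$. Therefore
\[
\mathbb{E}\sum_{i\in U}d_i(fg)^r\le m\Big(\frac1q+(1-\alpha)^r\Big)\le\frac{2m}q .
\]
We find an outcome with $\sum_i d_i(fg)^r\le2m/q$ by the method of conditional expectations. Indeed, $d_i(fg)=\sum_A g(A)\int_Af\,d\mu_i$ is a sum over $O(n)$ atoms and $r$ is a constant. So the $r$-th power expands into polynomially many terms, and the conditional expectation of each term is a product over the independent factors.

An agent with share less than $\rho$ has $d_i(fg)^r>(1-\frac1{2r})^r\ge\frac12$. Hence there are at most $4m/q$ such agents.
\end{proof}

\subsection{From most agents to all agents}

Repairing the agents that failed may harm others. We confine the repair to a set that matters to every failed agent but has very small total value. The few other agents to whom it matters can then be included in the same repair.

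\begin{lemma}\label{lem:repair}
In polynomial time we can find a multiplier $g'$ with at most $m$ cuts such that every agent in $U$ has share at least $\tau$ under $fg'$.
\end{lemma}

\begin{proof}
Take $g$ from Lemma~\ref{lem:most}. Let $T$ be the set of agents with share less than $\rho$ under $fg$, so that $|T|\le4m/q$. If $T$ is empty, let $g'=g$.

Otherwise we construct unions of atoms $[0,1]=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_t$. To obtain $Z_{j+1}$, apply Lemma~\ref{lem:halve} with $Y=Z_j$, with $h\equiv1$, and with the measures $\lambda$ and $\mu_i$ for $i\in T$. Let $Z_{j+1}$ be the part of $Z_j$ on which the resulting multiplier is $+1$. In each step, every one of these measures keeps between $1/4$ and $3/4$ of its value. So each of them is at least $4^{-t}$ on $Z_j$. By (K3), the sum in the hypothesis of Lemma~\ref{lem:halve} is then at most $2\cdot4^t\tau=1/8$, as required.

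The set $Z=Z_t$ has at most $8t(|T|+1)\le16t|T|$ boundary points in $(0,1)$. By \eqref{eq:const}, it satisfies
\[
\mu_i(Z)\ge4^{-t}\quad\text{for all }i\in T,\qquad\qquad \lambda(Z)\le(3/4)^tm\le\rho m/q .
\]
Let $T'=T\cup\{i\in U:\mu_i(Z)\ge\rho/2\}$. Then $|T'|\le6m/q$, and $\mu_i(Z)\ge4^{-t}$ for all $i\in T'$. So we may apply Lemma~\ref{lem:halve} once more, with $Y=Z$, with $h=f$, and with the measures of the agents in $T'$. Let $\chi$ be the resulting multiplier. Define $g'=\chi$ on $Z$ and $g'=g$ elsewhere.

Under $fg'$, an agent $i\in T'$ has share at least $\mu_i(Z)/4\ge\tau$ in $Z$. Any other agent had share at least $\rho$ under $fg$ and has measure less than $\rho/2$ on $Z$, so she keeps share at least $\rho/2\ge\tau$. Finally, by \eqref{eq:const}, the number of cuts of $g'$ is at most
\[
m-\frac m{200}+16t|T|+8|T'|\le m-\frac m{200}+\frac{(64t+48)\,m}{q}\le m .\qedhere
\]
\end{proof}

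\begin{proof}[Proof of Theorem~\ref{thm:easy}]
Output $fg'$. By (K1) and Lemma~\ref{lem:repair}, it has at most $(n-m)+m=n$ cuts. The agents in $U$ have share at least $\tau$ by Lemma~\ref{lem:repair}. The agents outside $U$ have share at least $\tau$ by (K2), since $g'$ is constant on every atom. So every discrepancy is at most $\epsilon_0=1-2\tau$.
\end{proof}

\section{Conclusion and Future Work}

Unless $\mathrm{PPAD}\subseteq\mathrm{FP}$, the number of additional cuts needed to make Consensus-halving tractable is linear in the number of agents, for every fixed discrepancy in $(0,1/3)$. We have not determined the constant, and our $\delta$ is inherited from the PCP theorem. In particular, the question of \cite{FFGZ} about two cuts per agent remains open. We also do not know whether the problem with $(1+\delta)n$ cuts is PPA-hard, or whether $O(n)$ cuts suffice for an efficient exact algorithm.

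With $n$ cuts, the problem is PPA-complete for $\epsilon<1/3$ and lies in PPAD for $\epsilon\ge1/3$ \cite{LXY}. We have shown that it lies in FP for $\epsilon\ge\epsilon_0$. Our proof gives $\epsilon_0=1-2^{-1003}$ and a polynomial running time of very large degree, so the result is a qualitative one. The main remaining question is whether the problem is PPAD-complete for some $\epsilon\ge1/3$, or whether tractability already begins at $1/3$.

\end{document}
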